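\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\eu}{\mathop{\rm eu}}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\begin{document}

\begin{center}
\large\bf Sharp bounds for birational models of Fano hypersurfaces\\
and finite covers of the projective space
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.3cm}

\begin{quote}\small
Let $V$ be a non-singular Fano hypersurface of degree $d$ and odd dimension $n\geqslant 3$. We show that on every projective variety birational to $V$, the rational curves of minimal degree through a general point have total degree at least $(d-1)!$. This bound is sharp. It follows that $V$ is not birational to a hypersurface of degree less than $d-1$, however singular, and for $n\geqslant 4^{d-2}$ not to one of degree less than $d$. If the fibres of a fibration on $V$ are covered by lines, they have dimension at least $d-1$. We assume neither generality nor a bound on the index. The theorem extends to finite covers of the projective space and to very general hypersurfaces of even dimension.

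Bibliography: 30 titles.
\end{quote}

\noindent 14E05, 14E08, 14J45

\section*{Introduction}

{\bf 0.1. Statement of the main result.} We work over $\CC$. Take integers $n\geqslant 3$, $d\geqslant 2$, $l\geqslant 1$, put $q=dl$, and let
$$
V=\{F=\xi^d+F_1(x)\xi^{d-1}+\dots+F_d(x)=0\}\subset\PP(1^{n+1},l),\qquad \deg F_i=il,
$$
be non-singular. This is a $d$-sheeted cover of $\PP^n$. For $l=1$ it is an arbitrary non-singular hypersurface of degree $d$ in $\PP^{n+1}$. Set
$$
\rho=(d-1)l.
$$
Then $\mathop{\rm Pic}V=\ZZ H$ and $K_V=-rH$ with $r=n+1-\rho$. We assume that $r\geqslant 1$.

For $r=1$, $d\geqslant 5$, $l\geqslant 2$, Pukhlikov \cite{Pu19} proved that a general $V$ is birationally superrigid. For $r\geqslant 2$ rigidity fails, but the question behind it remains: how far can $V$ be simplified by a birational map? We obtain a bound that holds in every index, under the following condition.

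(A) The class in $H^*(V,\QQ)$ of every algebraic cycle is a polynomial in $H$.

By the Lefschetz theorem, (A) holds for {\it every} $V$ of odd dimension. By the Noether--Lefschetz theorem it also holds for a very general hypersurface of degree $d\geqslant 3$ and even dimension.

Let $W$ be a uniruled subvariety of a projective space, with any singularities. Denote by $\delta(W)$ the least degree of a rational curve through a general point of $W$. The rational curves of that degree through that point form a complete family, say of dimension $\alpha$. Denote by $N(W)\geqslant 1$ the number of its members that meet $\alpha$ general linear subspaces of codimension 2.

{\bf Theorem 0.1.} {\it Assume (A). Every projective variety $W$ birational to $V$ satisfies, in every projective embedding, the inequality}
$$
\delta(W)\,N(W)\geqslant\rho!.
$$

{\bf Corollary 0.1.} {\it Assume (A).

{\rm (i)} Every hypersurface in $\PP^{n+1}$ birational to $V$ has degree at least $\rho$.

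{\rm (ii)} If $l=1$, $d\geqslant 3$ and $n\geqslant 4^{d-2}$, then every hypersurface in $\PP^{n+1}$ birational to $V$ has degree at least $d$.}

{\bf Corollary 0.2.} {\it Assume (A). Let $V$ be birational to $W\subset S\times\PP^s$, where $S$ is projective and $W\to S$ is surjective. Let $W_\circ\subset\PP^s$ be a general fibre, of dimension $m\geqslant 1$.

{\rm (i)} If $W_\circ$ is covered by lines, then $m\geqslant\rho$.

{\rm (ii)} If $W_\circ$ is a hypersurface of degree $d'\leqslant m$, then $d'\geqslant\rho$.

{\rm (iii)} If $W_\circ$ is a non-singular Fano variety of Picard number 1, then $m\geqslant c_0\rho^{1/5}$, where $c_0>0$ is an absolute constant.}

The case $m=1$ of (i) says that $V$ is not ruled, hence not rational, unless it is a quadric.

Theorem 0.1 and Corollary 0.2 (i), (ii) are sharp for every hypersurface $V$ that contains a $\PP^{d-1}$, in particular for all hypersurfaces with $n\gg d$. Indeed, the projection from this subspace has as fibres hypersurfaces of degree and dimension $d-1$. Condition (A) cannot be omitted, since there are rational non-singular cubics of every even dimension. We prove nothing when (A) fails, and for $n<4^{d-2}$ we do not exclude models of degree $d-1$.

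{\bf Proof of Corollary 0.2.} Embed $W$ by $\cO_S(j)\boxtimes\cO(1)$ with $j\gg 0$, so that the minimal curves lie in the fibres.

In (i) and (ii) we have $\delta=1$, and $N$ is the degree of the top-dimensional part of the variety of lines through a general point of $W_\circ$. Landsberg \cite{La} proved that if finitely many lines pass through a general point of an $m$-fold, then there are at most $m!$ of them. Applied to a section of $W_\circ$ by $\alpha$ general hyperplanes, this gives $N\leqslant m!$. In (ii) the lines through a point are given by equations of degrees $1,\dots,d'$, so $N\leqslant d'!$ by B\'ezout's theorem \cite[12.3]{Fu}.

In (iii), $W_\circ$ is covered by rational curves of anticanonical degree $\leqslant m+1$, and $(-K)^m\leqslant(m(m+1))^m$, see \cite[Chapter V]{Ko96}. The system $|-\kappa K|$ with $\kappa=m(m+3)/2$ separates points \cite{AS}. After a general projection we may therefore assume that $W_\circ\subset\PP^{m+1}$ has degree $\Delta\leqslant(\kappa m(m+1))^m$ and $\delta\leqslant\kappa(m+1)$. Polynomial maps of degree $\delta$ with a fixed leading term form an affine space of dimension $(m+2)\delta$. In that space our $N$ curves give distinct components of a set defined by equations of degree $\leqslant\max(\Delta,2\delta)$. Hence $N\leqslant\max(\Delta,2\delta)^{(m+2)\delta}$, and $\log\rho!=O(m^5\log 2m)$. Q.E.D.

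{\bf Proof of Corollary 0.1.} Since $\rho\leqslant n$, part (i) is Corollary 0.2 (ii) with $S$ a point.

For (ii) we must exclude a hypersurface $W$ of degree $d-1$. Let $j\leqslant d-3$. Extending a $j$-plane in $W$ to a $(j+1)$-plane amounts to solving at most $\binom{2d-4}{d-2}\leqslant n-j$ equations in $\PP^{n-j}$. So $W$ contains a $\PP^{d-2}$. Project from it. Either $W$ is a cone, hence ruled, or the fibres are hypersurfaces of dimension $d-2$ and degree $\leqslant d-2$. Both cases contradict Corollary 0.2. Q.E.D.\vspace{0.2cm}

{\bf 0.2. The structure of the paper.} On $V$, the minimal curves of $W$ are singled out by their contacts with the base locus of the birational map. We know nothing about that locus. We use only the fact that the contact conditions at distinct points of a curve are independent.

In \S 1 we express this independence by the notion of a multiplicative system of complex cobordism classes on spaces of jets, and attach a generating series to each system. In \S 2 we show that every such series comes from an explicit hypergeometric model. We deduce that its logarithmic derivatives have no poles modulo the prime powers dividing $\rho!$. In \S 3 we build a multiplicative system from $W$ and find a pole whose residue counts minimal curves.\vspace{0.2cm}

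{\bf 0.3. Historical remarks.} Results for all non-singular hypersurfaces begin with the cubic threefold \cite{CG} and the quartic threefold \cite{IM}. De Fernex \cite{dF} treated index 1 in every dimension. General hypersurfaces of index 2 were studied in \cite{Pu13}. Bounds for the fibre dimension in higher index are asked for in \cite[Problem 14]{dF2}.

For very general hypersurfaces, the degeneration methods of \cite{Ko95,Sch} now give stable non-rationality for $d\geqslant 4$ in all dimensions \cite{Ho,BBPZ}. When $d$ is comparable with $n$, they also bound the degrees of maps to ruled varieties and conic bundles \cite{CS,Fi}. Quantum cohomology gives the non-rationality of a very general cubic fourfold \cite{KKPY}. None of these results applies to an arbitrary non-singular hypersurface of large index. Stably rational non-singular cubics exist in all dimensions $\geqslant 3$ \cite{TZ}, so Theorem 0.1 has no stable version.

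The proof borrows several ideas.
\begin{itemize}
\item Polynomial maps and their hypergeometric series come from Givental \cite{Gi}, and contact loci from \cite{ELM}.
\item Detecting classes on strata is the method of Atiyah and Bott \cite{AB}, used for multisingularities by Rim\'anyi \cite{Ri} and Kazarian \cite{Ka}.
\item Deriving integrality from factorization goes back to Kontsevich and Soibelman \cite{KS}.
\item Curve counts through a point were compared across birational maps in \cite{HLR}. Curve counts with values in Morava theories appear in \cite{AMS}.
\end{itemize}

\section{Multiplicative systems}

Subsection 1.1 fixes the cohomology theory. In Subsection 1.2 we stratify the stacks of jets, and in Subsection 1.3 we compare two multiplicative systems.\vspace{0.2cm}

{\bf 1.1. Complex cobordism.} Fix a prime $p$. Let $U^*(\cdot)$ be $p$-completed complex cobordism, with coefficient ring $U^*$. All our stacks are quotients by linear algebraic groups, and their cohomology is that of the Borel construction. A subscript denotes supports. For a finite complex each group $U^i$ is a finitely generated $\ZZ_p$-module. Hence there are no $\lim^1$ terms, and a class is determined by its restrictions to finite subcomplexes.

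We use Thom classes, Euler classes $\eu(\cdot)$, direct images under proper representable maps of smooth stacks, and the external powers
$$
{\bf P}_m\colon U^{2c}_Z(\cX)\to U^{2cm}_{[Z^m/S_m]}([\cX^m/S_m]),
$$
see \cite{Qu,BMMS}. These exist because the completed spectrum $MU$ is an $E_\infty$-algebra over $MU$. They commute with products, pull-backs, Thom classes and direct images. On the subgroups $S_{m'}\times S_{m''}$ and $S_{m''}\wr S_{m'}$, the operation ${\bf P}_m$ restricts to ${\bf P}_{m'}\times{\bf P}_{m''}$ and to ${\bf P}_{m'}{\bf P}_{m''}$, respectively.

Let $\GG=\CC^*$, let $\Theta$ be its standard character, and put $z=\eu(\Theta)$, so that $U^*(B\GG)=U^*[[z]]$. Write
$$
[w]=\eu(\Theta^w)=wz+\dots,\qquad [m]!=[1]\cdots[m].
$$
For a vector $k$ put $[k]!=\prod[k_i]!$ and $|k|=\sum k_i$. In $U^*(V)[[z]]$ put
$$
\langle j,w\rangle=\eu(\cO(j)\otimes\Theta^w),\qquad (j)_m=\prod_{w=1}^m\langle j,w\rangle,\qquad H=\langle 1,0\rangle.
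$$

{\bf Lemma 1.1.} {\it Let $\cX=[X/\Gamma]$, where $\Gamma$ has a central subgroup $\GG$ that acts trivially on $X$. If all weights of $\GG$ on a vector bundle $\cN$ over $\cX$ are non-zero, then $\eu(\cN)$ is not a zero divisor.}

{\bf Proof.} The pull-back by the action $B\GG\times\cX\to\cX$ is injective. Over a finite subcomplex $K$ of $\cX$, the pull-back of $\eu(\cN)$ is a product of classes $[w]$, $w\neq 0$, plus a nilpotent element. So it divides a power of that product. It remains to see that $[w]$ acts injectively on $U^*(K)[[z]]$.

The ring $U^*$ is a polynomial ring over $\ZZ_p$, and the coefficients of $z^{p^i}$, $i\geqslant 1$, in $[p]$ may be taken among its generators. The module $U^*(K)$ is finitely presented. Hence it has a finite filtration with quotients $U^*/{\mathfrak p}$, where the primes ${\mathfrak p}$ are extended from a subring in finitely many variables. Over each of these domains $[p]\neq 0$, and therefore $[w]\neq 0$. Q.E.D.\vspace{0.2cm}

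{\bf 1.2. Jets.} Fix a finite set of {\it colours} $i$, a vector $\beta^*=(e^*,(k^*_i))$ of non-negative integers, and an integer $M\geqslant qe^*+2$. Below, $\beta=(e,k)$ ranges over $0\leqslant\beta\leqslant\beta^*$. All series in the monomials $Q^\beta$ are truncated to this range.

A {\it configuration} of type $k\neq 0$ is a finite scheme $D$ with closed subschemes $D_i$ that admits an embedding in $\Aff^1_t$ under which
$$
D_i=\{P_i=0\},\qquad D=\Bigl\{\prod P_i^M=0\Bigr\},
$$
with $P_i$ monic of degree $k_i$. The embedding is not part of the data, and in families it is required only locally on the base. A second embedding is the same as a generator of the algebra $\cO_D$. So configurations form a smooth stack, and the space $\Aff^k=\prod\Aff^{k_i}$ of all $(P_i)$ is a smooth chart.

Write $(y_0,\dots,y_{n+1})=(x_0,\dots,x_n,\xi)$, and let $l_j$ be the weight of $y_j$. A scalar acts by $b\cdot y=(b^{l_j}y_j)$. A {\it jet} is a configuration together with a line bundle $\cL$ on $D$ and sections $y_j\in H^0(\cL^{l_j})$. Its {\it order} at a point of $D$ is the least order of vanishing of $x_0,\dots,x_n$ there. We introduce three stacks:
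\begin{itemize}
\item $\cJ_k$, the jets of type $k$ with order $\leqslant e^*$ at every point (an open condition);
\item $\cV_k\subset\cJ_k$, the closed substack $F(y)=0$;
\item $\cP_m$, the one-colour configurations of type $m$, with $M$ replaced by 2, equipped with a line bundle and no sections.
\end{itemize}
The stacks $\cJ_k$ and $\cP_m$ are smooth. Choosing bases of $H^0(\cO_D)$ and $H^0(\cL)$ presents them as quotients. For $k=\sum n_jk^{(j)}$, disjoint union defines an \'etale representable map
\begin{equation}\label{union}
\prod_j\bigl[\cJ_{k^{(j)}}^{\,n_j}/S_{n_j}\bigr]\to\cJ_k,
\end{equation}
and similarly for $\cP_m$.

Stratify $\cJ_k$ by the unordered list of the pairs (order, type) at the points of $D$. Arrange the strata first by decreasing number of points and then by increasing total order. Every initial union of strata is open. By (\ref{union}), every stratum is a product of symmetric powers of the {\it one-point strata} $\sigma_\beta$, $\beta=(e,k)$. We stratify $\cP_m$ and the sources of the maps (\ref{union}) in the same way.

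Let us describe $\sigma_\beta$. Here $D=\{t^s=0\}$ with $s=M|k|$. Modulo a unipotent group, the automorphisms of $(D,\cL)$ are the rotations of $t$ and the scalars. Let $\Theta$ be the tangent line to $D$, and let $\PP^\circ$ be $\PP(1^{n+1},l)$ without the point $x=0$. Setting $\cL=\cO(1)\otimes\Theta^e$ and sending a point $y$ to the jet $t^e\cdot y$, we get a map
$$
\iota_\beta\colon\PP^\circ\times B\GG\to\sigma_\beta.
$$
Under $\iota_\beta$, the coefficient of $t^i$ in a section of $\cL^j$ lies in a line bundle with Euler class $\langle j,je-i\rangle$.

On $\sigma_\beta$ the equation $F(y)=0$ forces $\ord\xi\geqslant le$, because $F$ is monic in $\xi$ and $s>qe$. Thus $y=t^e\cdot y'$ with $y'(0)\neq 0$ and $F(y')\equiv 0\bmod t^{s-qe}$. It follows that the reduced stack $\cV_k\cap\sigma_\beta$ is smooth, and that $\iota_\beta$ gives a homotopy equivalence of $V\times B\GG$ with it. If $u_\beta$ is its Thom class in $\sigma_\beta$, and $u_V$ is the Thom class of $V$ in $\PP^\circ$, then
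\begin{equation}\label{thom}
\iota_\beta^*u_\beta=u_V\cdot(l)_{le}\prod_{w=1}^{s-qe-1}\langle q,-w\rangle.
\end{equation}
The directions normal to $\sigma_\beta$ in $\cJ_k$ are the coefficients of the $P_i$ modulo translation, and the coefficients of $1,\dots,t^{e-1}$ in $x_0,\dots,x_n$. Hence the normal bundle $\cN_\beta$ has
\begin{equation}\label{normal}
\eu(\cN_\beta)=\frac{[k]!}{z}\,\bigl((1)_e\bigr)^{n+1}.
\end{equation}
The one-point stratum of $\cP_m$ has cohomology $U^*[[\theta,z]]$, where $\theta$ is the Euler class of the fibre of $\cL$.

{\bf Lemma 1.2.} {\it Consider a class with supports in $\cV_k$ on an open union of strata of $\cJ_k$. If it restricts to zero on every stratum, then it is zero. The same holds, without supports, for $\cP_m$ and for products of symmetric powers of these stacks.}

{\bf Proof.} Add the strata one at a time. Suppose the class vanishes off a closed stratum $\sigma$. Then it is the direct image of some $a\in U^*_{\cV_k\cap\sigma}(\sigma)\cong U^*(\cV_k\cap\sigma)$, and its restriction to $\sigma$ is $a\cdot\eu(\cN_\sigma)$. After discarding unipotent groups, the simultaneous rotation at all points of $D$ is central, and it has positive weights on $\cN_\sigma$. So $a=0$ by Lemma 1.1. The other cases are identical. Q.E.D.\vspace{0.2cm}

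{\bf 1.3. The series of a system.}

{\bf Definition 1.1.} A {\it multiplicative system} for $V$ is a collection of classes $\tau_k\in U^*_{\cV_k}(\cJ_k)$, $0\neq k\leqslant k^*$, of even degree linear in $k$, such that every map (\ref{union}) pulls $\tau_k$ back to $\prod_j{\bf P}_{n_j}(\tau_{k^{(j)}})$. Multiplicative systems $\varphi_m\in U^*(\cP_m)$, $m\geqslant 1$, are defined in the same way.

Define $I_\beta$ in the ring $U^*(V)[[z]]$, with all $[w]$, $w\neq 0$, inverted, by
\begin{equation}\label{defI}
\tau_k|_{\sigma_\beta}=u_\beta\cdot\eu(\cN_\beta)\cdot zI_\beta.
\end{equation}
For $k=0$ put $I_{(e,0)}=(q)_{qe}/\prod_j(l_j)_{l_je}$. Let $G_\beta$ be the restriction of $I_\beta$ to a point of $V$, and put
$$
G=\sum_\beta G_\beta Q^\beta=1+\dots.
$$

Call a class in $U^*(V)$ {\it ambient} if its Chern--Dold character is a polynomial in the hyperplane class over $U^*\otimes\QQ$. Call a system ambient if all the power series $\eu(\cN_\beta)zI_\beta$ have ambient coefficients. For odd $n$ every system is ambient.

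{\bf Proposition 1.1.} {\it Let $\tau,\tau'$ be ambient systems of the same degrees, and let $\beta=(e,k)$ with $k\neq 0$. Assume that $I_{(e',k')}=I'_{(e',k')}$ whenever $|k'|<|k|$, and also whenever $k'=k$ and $e'<e$. Then $z(I_\beta-I'_\beta)$ is a power series in $z$ with ambient coefficients.}

{\bf Proof.} By multiplicativity, $\tau_k$ and $\tau'_k$ agree on all strata that precede $\sigma_\beta$. By Lemma 1.2 they agree on the union of those strata. After $\sigma_\beta$ is added, their difference is therefore the direct image of $u_\beta a$ for some $a\in U^*(V)[[z]]$. By (\ref{defI}), $a=z(I_\beta-I'_\beta)$. The series $\eu(\cN_\beta)a$ is ambient, and $\eu(\cN_\beta)$ is invertible in the ring of Laurent series with rational ambient coefficients. So $a$ is ambient. Q.E.D.

{\bf Proposition 1.2.} {\it Let $V_0$ be another non-singular cover with the same $n,d,l$. For every ambient system for $V$ there is an ambient system for $V_0$ with the same series $G$.}

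{\bf Proof.} Join the two equations by a smooth path of non-singular ones. Consider the cohomology of $\cJ_k\times[0,1]$ with supports in the resulting family of substacks $\cV_k$. On each stratum, restriction to either end is an isomorphism, by the Thom isomorphism and Ehresmann's theorem. By the five lemma the same holds on $\cJ_k$ and on the sources of the maps (\ref{union}). These isomorphisms respect external powers, the classes $H$ and $z$, and (\ref{defI}). Q.E.D.

\section{Divisibility}

For an integral linear form $\lambda(\beta)$, define an operator $\partial$ on series by $\partial Q^\beta=[\lambda(\beta)]\,Q^\beta$. This section is devoted to the following theorem.

{\bf Theorem 2.1.} {\it Let $p^\nu$ be the largest power of $p$ dividing $\rho!$. Let $R$ be the ring of Witt vectors of ${\mathbb F}_{p^h}$ modulo $p^\nu$, where $h\gg 0$. There is a homomorphism $U^*\to R$ with the following properties. All $[w]$, $w\neq 0$, become invertible in $R((z))$. For every ambient system and every $\lambda$, the coefficients of $\partial G/G$ are mapped into $R[[z]]$.}

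In Subsection 2.1 we study systems on the stacks $\cP_m$. In Subsection 2.2 we use them to compute $G$, and in Subsection 2.3 we estimate its poles.\vspace{0.2cm}

{\bf 2.1. Systems without sections.} We write $\varphi_m(\theta,z)$ for the restriction of $\varphi_m$ to the one-point stratum, and put $\varphi_0=1$.

{\bf Proposition 2.1.} {\it Every class $\varphi_1\in U^*(\cP_1)=U^*[[\theta,z]]$ of even degree extends to a multiplicative system.}

{\bf Proof.} Suppose that $\varphi_j$ has been constructed for $j<m$. Multiplicativity prescribes the restriction of $\varphi_m$ to every stratum with at least two points. We build a class with these restrictions, one stratum at a time.

Let $\cX'$ be the union of the strata already treated, let $\sigma$ be the next one, and put $\cX=\cX'\cup\sigma$. Suppose $\sigma$ has $n_j$ points of type $j$. Then the \'etale map $\prod[\cP_j^{\,n_j}/S_{n_j}]\to\cX$ is an isomorphism over $\sigma$. So it is an isomorphism on cohomology with supports in $\sigma$, and we get a Mayer--Vietoris sequence. The class $\prod{\bf P}_{n_j}(\varphi_j)$ has the prescribed restrictions on all strata of the source, by the rules of Subsection 1.1. By Lemma 1.2 it agrees over $\cX'$ with the class already built. The two classes therefore glue.

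The last stratum is the one-point stratum. It has no cohomology of odd degree, so the class extends to $\cP_m$. The extension is multiplicative by Lemma 1.2. Q.E.D.

{\bf Proposition 2.2.} {\it Take finitely many multiplicative systems $\varphi^v$ and vectors $\beta_v\neq 0$. For $a\in\ZZ$ put
$$
\Phi_a=\prod_v\sum_{m\geqslant 0}\frac{\varphi^v_m([a],z)}{[m]!}\,Q^{m\beta_v}.
$$
There is a series $\Psi$ with constant term 1 such that, for all $a$ and $\gamma$, the series $\Phi_a\Psi$ and $\partial(Q^\gamma\Phi_a)\Psi$ have coefficients in $U^*[[z]]$.}

{\bf Proof.} Let $\GG$ act on $\PP^1$ with tangent line $\Theta$ at 0. Linearize $\cO(a)$ so that its fibres at 0 and $\infty$ are $\Theta^a$ and the trivial line. A divisor $\Delta$ of degree $m$ on $\PP^1$ gives the object $(2\Delta,\Delta,\cO(a)|_{2\Delta})$ of $\cP_m$. So $\varphi^v_m$ defines an equivariant class on the space $\PP^m$ of such divisors.

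Integrate the product of these classes over $\prod_v\PP^{m_v}$. The result lies in $U^*[[z]]$. The fixed points are the collections of divisors $m'_v\cdot 0+m''_v\cdot\infty$. By the localization formula and multiplicativity, the generating series of the integrals is $\Phi_a\Psi$, where $\Psi$ is obtained from $\Phi_0$ by substituting $[-1]$ for $z$.

The hyperplane of divisors that contain 0 defines an equivariant line bundle on $\PP^{m_v}$. Its weight at the fixed point above is $m'_v$. Hence there is an equivariant line bundle with weights $\lambda(\gamma+\sum m'_v\beta_v)$. Inserting its Euler class in the integrals gives $\partial(Q^\gamma\Phi_a)\Psi$. Q.E.D.\vspace{0.2cm}

{\bf 2.2. Model systems.} Let $J$ be the set of indices $j>(n-1)/2$, and let $L=\{y_j=0,\ j\in J\}$. This is a linear space of dimension $\lfloor(n-1)/2\rfloor$. A general $V$ containing $L$ is non-singular. Off $L$ this is Bertini's theorem. On $L$, the derivatives $\partial F/\partial x_j$, $j\in J$, $j\leqslant n$, are more than $\dim L$ general forms, so they have no common zero. By Proposition 1.2 we may assume for the rest of \S 2 that $L\subset V$.

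The link of the cone over $V$ is $(n-1)$-connected and is a circle bundle over $V$. By the Gysin sequence and Poincar\'e duality, $H^*(V,\ZZ)$ is torsion free. Its intersection with $\QQ H^i$ is generated by $H^i$ if $i\leqslant n/2$, and by the class of a linear subspace of $L$ if $i>n/2$. Subtracting leading terms in the skeletal filtration, we see that
\begin{equation}\label{generate}
\mbox{every ambient class lies in }\ U^*[H]+U^*[H]\cdot[L].
\end{equation}

A {\it model} is a finite set of auxiliary colours $v$, each declared {\it ordinary} or {\it special}. Each $v$ carries a vector $\beta_v=(e_v,k_v)\leqslant\beta^*$ with $k_v\neq 0$, and a system $\varphi^v$ as in Subsection 2.1. We now associate with a model a multiplicative system for $V$.

Let $m=(m_v)$ satisfy $\sum m_vk_v=k$. Consider configurations with subschemes $D_v$ of degree $m_v$ and with $D=M\sum|k_v|D_v$. Put
$$
B=\sum_v e_vD_v,\qquad \Gamma=\sum_{v\ {\rm special}}D_v.
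$$
Let ${\cal B}_m$ be the smooth stack of jets of order $\leqslant e^*$ on such configurations in which $y_j$ vanishes on $l_jB$ for all $j$, and on $l_jB+\Gamma$ for $j\in J$. Setting $D_i=\sum k_{v,i}D_v$ gives a finite map ${\cal B}_m\to\cJ_k$.

Since $F$ lies in the ideal of $L$, the section $F(y)$ vanishes on $qB+\Gamma$. It is thus a section of the vector bundle $H^0({\cal I}_{qB+\Gamma}\cL^q)$ on ${\cal B}_m$. Pulling back the Thom class by this section gives a class supported where $F(y)=0$. Multiply it by the classes $\varphi^v_{m_v}$ evaluated on $(2D_v,D_v,{\cal I}_B\cL|_{2D_v})$. This makes sense because ${\cal I}_B\cL$ is invertible on $D-B\supset 2D_v$. Take the direct image on $\cJ_k$, and sum over $m$. Call the result $\tau'_k$. The degrees of the $\varphi^v$ will be chosen so that $\deg\tau'_k$ is a given linear function of $k$.

Over the source of a map (\ref{union}), the stack $\coprod_m{\cal B}_m$ becomes the product of symmetric powers of the corresponding stacks for the $k^{(j)}$. The class on it becomes the product of the external powers. Hence $\tau'$ is multiplicative.

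{\bf Lemma 2.1.} {\it Put $\kappa=\sum_{v\ {\rm special}}m_v$. Then $I'_\beta$ is a sum of terms indexed by the pairs $(a,m)$ with $a\geqslant 0$ and $\beta=(a,0)+\sum m_v\beta_v$. If $\kappa\leqslant a$, the term is
\begin{equation}\label{model}
\frac{(q)_{qa-\kappa}}{\prod_{j\notin J}(l_j)_{l_ja}\prod_{j\in J}(l_j)_{l_ja-\kappa}}\ \prod_v\frac{\varphi^v_{m_v}(\langle 1,a\rangle,z)}{[m_v]!}.
\end{equation}
If $\kappa>a$, the term is supported on $L$. If $a=0$ and $m$ consists of a single special colour $v$ taken once, the term is $[L]\,\varphi^v_1(H,z)/z$. In particular, $\tau'$ is ambient.}

{\bf Proof.} Over the chart $\Aff^k$, the map of configurations is a finite equivariant map $\prod\Aff^{m_v}\to\Aff^k$, and only the origin lies over the origin. By the self-intersection formula we may restrict to the origin before taking the direct image, provided we multiply by $[k]!/\prod[m_v]!$.

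Over the origin put $b=\deg B$ and $a=e-b$. There ${\cal B}_m$ is defined by the vanishing of the first $l_jb$ coefficients of $y_j$ for $j\notin J$, and of the first $l_jb+\kappa$ for $j\in J$. The preimage of ${\cal B}_m$ under $\iota_\beta$ is empty if $a<0$, is $L$ if $0\leqslant a<\kappa$, and is everything if $\kappa\leqslant a$.

In the last case the vanishing coefficients contribute their Euler class
$$
\prod_{j\notin J}\frac{(l_j)_{l_je}}{(l_j)_{l_ja}}\ \prod_{j\in J}\frac{(l_j)_{l_je}}{(l_j)_{l_ja-\kappa}}.
$$
The coefficients of $t^i$ in $F(y)$, for $qb+\kappa\leqslant i<s$, contribute
$$
u_V\cdot(q)_{qa-\kappa}\prod_{w=1}^{s-qe-1}\langle q,-w\rangle.
$$
The fibre of ${\cal I}_B\cL$ has Euler class $\langle 1,a\rangle$. Comparing with (\ref{thom}), (\ref{normal}) and (\ref{defI}), we get (\ref{model}).

Now let $a=0$ and $\kappa=1$. The coefficient of $t^{qe}$ in $F(y)$ is then absent. Instead, the coefficients of $t^{l_je}$ in $y_j$, $j\in J$, cut out $L$ transversally. So $u_V$ is replaced by the Thom class of $L$ in $\PP^\circ$, which is $u_V[L]$. Q.E.D.

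{\bf Proposition 2.3.} {\it For every ambient system $\tau$ there is a model with $I'_\beta=I_\beta$ for all $\beta\leqslant\beta^*$.}

{\bf Proof.} The equality for $k=0$ holds for every model. Start with the empty model, and go through the remaining $\beta$ by increasing $|k|$ and then by increasing $e$. At the step $\beta$, Proposition 1.1 and (\ref{generate}) give
$$
I_\beta-I'_\beta=\bigl(f_1(H,z)+f_2(H,z)[L]\bigr)/z
$$
with $f_1,f_2\in U^*[[\theta,z]]$ homogeneous. Add one ordinary and one special colour, both with $\beta_v=\beta$. Give them the systems that extend $f_1$ and $f_2$, which exist by Proposition 2.1. By Lemma 2.1 this corrects $I'_\beta$ and leaves the earlier coefficients unchanged. Q.E.D.\vspace{0.2cm}

{\bf 2.3. Proof of Theorem 2.1.} Restrict the formula of Lemma 2.1 to a point of $V\setminus L$. By Proposition 2.3, $G$ is a finite sum of terms
\begin{equation}\label{terms}
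f(z)\,C\,Q^\gamma\Phi_a,\qquad f\in U^*[[z]].
\end{equation}
Here $\Phi_a$ is formed from the ordinary colours, $\kappa\leqslant a\leqslant e^*$, and
$$
C=\frac{[la-\kappa+1]\,[la-\kappa+2]\cdots[qa-\kappa]}{([a]!)^{\dim L+1}\,([a-\kappa]!)^{n-\dim L}\prod_{v\ {\rm special}}[m_v]!}.
$$

Choose $h$ with $p^h>(n+2)e^*$. Over the Witt vectors of ${\mathbb F}_{p^h}$ there is a formal group law with $[p]=pz+z^{p^h}$, by \cite{LT}. By Quillen's theorem it defines a homomorphism $U^*\to R$. Each $[w]$, $w\neq 0$, is non-zero modulo $p$, hence invertible in $R((z))$. Up to a unit, $[w]$ is the product of $z$ and of the series
$$
\pi_i=[p^i]/[p^{i-1}]=p+[p^{i-1}]^{p^h-1}
$$
over those $i\geqslant 1$ for which $p^i$ divides $w$.

We claim that $C\in R[[z]]$. For $a=0$ we have $C=1$. Otherwise define $b$ by $p^b\leqslant a<p^{b+1}$. The denominator of $C$ has at most $(n+2)a$ factors $[w]$, each with $w\leqslant a$. So it divides $[p^b]^{p^h-1}$. The numerator is a product over $\rho a$ consecutive integers. Hence the number of its factors $\pi_i$ with $i>b$ is at least
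$$
\sum_{i>b}\Bigl\lfloor\frac{\rho a}{p^i}\Bigr\rfloor\geqslant\sum_{i\geqslant 1}\Bigl\lfloor\frac{\rho}{p^i}\Bigr\rfloor=\nu.
$$
Each of these factors is congruent to $p$ modulo $[p^b]^{p^h-1}$. Since $p^\nu=0$ in $R$, the numerator is divisible by $[p^b]^{p^h-1}$. This proves the claim.

By (\ref{terms}) and Proposition 2.2, both $G\Psi$ and $(\partial G)\Psi$ now have coefficients in $R[[z]]$. The constant term of $G\Psi$ is 1, so their quotient has coefficients in $R[[z]]$ too. Q.E.D.

\section{Minimal rational curves}

We now prove Theorem 0.1. In Subsection 3.1 we select a class of minimal curves, and in Subsection 3.2 we construct its multiplicative system. In Subsections 3.3 and 3.4 we interpret and compute the coefficients $G_\beta$ that we need. Subsection 3.5 completes the argument.\vspace{0.2cm}

{\bf 3.1. The choice of a class.} Let $\chi\colon V\dashrightarrow W$ be birational. Write $\delta=\delta(W)$, $N=N(W)$, and let $\Lambda_1,\dots,\Lambda_\alpha$ be the general subspaces in the definition of $N$. Take a common resolution of $V$ and $W$, and blow up the preimages of the $\Lambda_j$ in turn. We obtain a non-singular projective variety $Y$. Let $A$ be the pull-back of $\cO_W(1)$, and let $R_j$ be the divisor over $\Lambda_j$.

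Let $E_1,\dots,E_\mu$ be the prime exceptional divisors of $Y\to V$, with discrepancies $a_1,\dots,a_\mu$. Let $E_0$ be the divisor on $Y$ of a general linear form $g_0(x)$, and put $a_0=0$. Our colours are $i=0,\dots,\mu$.

Now choose a general point $o\in V$ and a vector representing it. In particular, $o$ lies on the image of no $E_i$, the map $\chi$ is an isomorphism near $o$, and $\partial F/\partial\xi(o)\neq 0$. Lift the $N$ curves through $\chi(o)$ to $Y$. They are free, since $o$ is general. A deformation of one of them that still passes through $o$ has $A$-degree $\delta$ and meets every $R_j$, so it is again one of the $N$ curves. Therefore the normalization $\gamma\colon\PP^1\to Y$ of each of them satisfies
\begin{equation}\label{free}
\gamma^*T_Y=\cO(2)\oplus\cO^{n-1}.
\end{equation}
Each is a general member of a family of free curves. So it meets $\bigcup E_i$ transversally, at non-singular points of this divisor \cite[II.3]{Ko96}.

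Among the numerical classes of these curves, take the one on which a general ample class is smallest. Let $c\leqslant N$ be the number of our curves in that class. Perturbing the ample class, we find very ample classes $A_0,\dots,A_\mu$ that span $\mathop{\rm Pic}Y\otimes\QQ$ and all attain their minimum on the chosen class. Let $e^*$ and $k_i^*$ be the degrees of $H$ and $E_i$ on it. This defines $\beta^*$. Note that $k^*\neq 0$, because $k^*_0=e^*$.

Let ${\cal A}$ be the finite set of the free classes $A$, $A-R_j$ and $A_j$. Write $A'\in{\cal A}$ as
$$
A'=m'H-\sum_{i\geqslant 1}b_iE_i.
$$
Here $b_i\geqslant 0$, and $b_i>0$ if $A'$ is ample. The sections of $A'$ are the forms $g$ of degree $m'$ with $\ord_{E_i}g\geqslant b_i$. For $\beta=(e,k)$ put $A'\cdot\beta=m'e-\sum_{i\geqslant 1}b_ik_i$. Thus $A\cdot\beta^*=\delta$. Choose $M\geqslant qe^*+2$ larger than all the $b_i$.\vspace{0.2cm}

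{\bf 3.2. Contact loci.} In $\cJ_k$ consider the jets with the following properties. The $D_i$ are reduced and disjoint. At each point of $D_i$ the jet has order 0 and comes from an arc in $Y$ centred on $E_i$. Let $\cC_k\subset\cV_k$ be the closure of this set, with its reduced structure. It is irreducible, and the maps (\ref{union}) pull it back to products of the $\cC_{k^{(j)}}$. On $\cC_k$ we have
\begin{equation}\label{contact}
P_0\mid g_0(y),\qquad \prod_{i\geqslant 1}P_i^{b_i}\ \Big|\ g(y)\quad\mbox{for all }g\in H^0(A'),\ A'\in{\cal A},
\end{equation}
because these closed conditions hold on a dense subset. We denote the quotient $g(y)/\prod P_i^{b_i}$ by $g^\flat$.

Take an arc transversal to $E_i$ at a general point. Along it the Jacobian of $Y\to V$ vanishes to order $a_i$, so the differential of the map of jets has kernel of dimension at most $a_i$. Hence
\begin{equation}\label{codim}
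\mathop{\rm codim}(\cC_k\subset\cJ_k)\leqslant M|k|+\sum k_i(a_i+1).
\end{equation}

{\bf Proposition 3.1.} {\it There is an ambient multiplicative system in which $\tau_k$ is the direct image of 1 from a resolution of $\cC_k$.}

{\bf Proof.} By induction on $|k|$ we construct non-zero ideal sheaves ${\mathfrak b}_k$ on $\cC_k$ with two properties: the blow-up of ${\mathfrak b}_k$ is smooth, and ${\mathfrak b}_k$ pulls back to ${\mathfrak b}_{k'}{\mathfrak b}_{k''}$ on $\cC_{k'}\times\cC_{k''}$ whenever $k=k'+k''$.

These products, for $k',k''\neq 0$, form an \'etale cover of the locus where $D$ has at least two points. The ideals agree on the overlaps, as one sees on the common refinement of two decompositions of $D$. So they descend to that locus. Extend the resulting ideal to an ideal ${\mathfrak b}$ on $\cC_k$. Its blow-up is smooth over that locus, being \'etale locally a product of smooth blow-ups.

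Resolve the remaining singularities by blow-ups centred over the singular locus. This is possible for stacks, since resolution is functorial for smooth morphisms \cite{Te}. For some $a\geqslant 1$ the composite is the blow-up of an ideal ${\mathfrak b}_k={\mathfrak b}^a{\mathfrak c}$, where ${\mathfrak c}$ is trivial off the one-point locus. Replace all earlier ideals by their $a$-th powers. This completes the induction.

Over the source of (\ref{union}), the resolution of $\cC_k$ is the product of the symmetric powers of the resolutions of the $\cC_{k^{(j)}}$. Hence the classes $\tau_k$ are multiplicative. By Riemann--Roch, the Chern--Dold character of $\tau_k$ is a combination of classes of algebraic cycles on $\cV_k$. Their refined pull-backs by $\iota_\beta$ are algebraic cycles on $V\times B\GG$. By (A) the system is ambient. Q.E.D.

This is the only place where (A) is used. From now on $G$ is the series of this system.\vspace{0.2cm}

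{\bf 3.3. Polynomial maps.} For $\beta=(e,k)$ with $k\neq 0$, let $Z_\beta$ be the affine space of collections $(P_i;y)$ with $(P_i)\in\Aff^k$ and
$$
y_j(t)=o_jt^{l_je}+\mbox{terms of lower degree}.
$$
The group $\GG$ acts on it with positive weights, and $\eu(Z_\beta)=[k]!\,([e]!)^{n+1}[le]!$. Let $\Sigma_\beta\subset Z_\beta$ be the scheme-theoretic preimage of $\cC_k$. Since $\deg F(y)<qe<s$, we have $F(y)=0$ identically on $\Sigma_\beta$.

To remove the excess in this intersection, allow $\xi(t)$ to be replaced by $\xi(t)+t^{le}\eta(t)$, where $\deg\eta<s-qe$. On the enlarged space consider the coefficients of $t^{qe},\dots,t^{s-1}$ in the remainder of $F(y)$ modulo $\prod P_i^M$. They vanish on $Z_\beta=\{\eta=0\}$. Along $Z_\beta$ their Jacobian with respect to $\eta$ is triangular, with diagonal entries $\partial F/\partial\xi(o)\neq 0$. So $Z_\beta$ is a connected component of their zero scheme.

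Remove the other components, and call the remaining $\GG$-invariant open set $Z'_\beta$. It is a smooth subvariety of the chart $\Aff^k\times\Aff^{(n+2)s}$ of the stack of jets. The preimage of $\cC_k$ in it is exactly $\Sigma_\beta$, and
\begin{equation}\label{dim}
\dim Z'_\beta=|k|+re+M|k|.
\end{equation}
The pull-back of $\tau_k$ to $Z'_\beta$ is the Thom class of $Z_\beta$ multiplied by an equivariant class $\varepsilon_\beta$ on $Z_\beta$ with supports in $\Sigma_\beta$.

{\bf Lemma 3.1.} {\it After forgetting supports, $\varepsilon_\beta=G_\beta\cdot\eu(Z_\beta)$. In particular, $G_\beta=0$ if $\Sigma_\beta$ is empty.}

{\bf Proof.} Restrict to the line of constant polynomials $\eta$ through the origin of $Z_\beta$. We get the Thom class of a point multiplied by $\varepsilon_\beta\prod_{w=1}^{s-qe-1}[-w]$. This line is the image under $\iota_\beta$ of a line in $\PP^\circ$ transversal to $V$ at $o$. Now apply (\ref{thom}), (\ref{normal}) and (\ref{defI}). Q.E.D.\vspace{0.2cm}

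{\bf 3.4. The schemes $\Sigma_\beta$.} We first control the constant maps that arise from taking closures.

{\bf Lemma 3.2.} {\it If the jet $P_i=t^{k_i}$, $y=t^e\cdot o$ belongs to $\cC_k$, where $k\neq 0$, then $A\cdot(e,k)\geqslant\delta$.}

{\bf Proof.} This jet is the reduction of a point $(P_i;y)$ of the dense subset that defines $\cC_k$, with coefficients in the valuation ring of the field of Puiseux series. Let $t_0$ be a root of some $P_i$. Then $y(t_0)$ is a point of the image of $E_i$, so its reduction in $V$ is not $o$.

For $0<\epsilon\leqslant 1$, let $|\cdot|_\epsilon$ be the Gauss norm of the disc $|t-t_0|\leqslant\epsilon$, and put $\|y\|_\epsilon=\max_j|y_j|_\epsilon^{1/l_j}$. Rescale the disc to radius 1, rescale $y$ to norm 1, and reduce. This gives a map $\gamma_\epsilon\colon\PP^1\to\PP(1^{n+1},l)$.

The dominant terms of $y$ in powers of $t-t_0$ change at only finitely many radii. Between those radii $\gamma_\epsilon$ is constant, and the images of the $\gamma_\epsilon$ form a connected chain. It starts at the point $o$ for $\epsilon=1$ and ends at the reduction of $y(t_0)$. So there is a largest $\epsilon<1$ for which $\gamma_\epsilon$ is non-constant, and for it $\gamma_\epsilon(\infty)=o$.

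Since $(t-t_0)^M$ divides $F(y)$, we have $|F(y)|_\epsilon\leqslant\epsilon^M$. On the other hand $\|y\|_\epsilon\geqslant\epsilon^e$. As $M>qe$, the curve $\gamma_\epsilon$ lies in $V$.

Take $g\in H^0(A)$ with $g(o)\neq 0$. The polynomial $g^\flat$ reduces to $g(o)t^{A\cdot(e,k)}$, so it has at most $A\cdot(e,k)$ zeros in our disc. For any $g_1\in H^0(A)$, the function $(g_1/g)\circ\gamma_\epsilon$ is the reduction of $g_1^\flat/g^\flat$, and it is regular at $\infty$. Hence $\chi\circ\gamma_\epsilon$ has degree at most $A\cdot(e,k)$. It is a non-constant rational curve through $\chi(o)$, so its degree is at least $\delta$. Q.E.D.

Each of the $c$ curves of the chosen class gives a subset of $\Sigma_{\beta^*}$. It consists of the parametrizations $\gamma$ with $\gamma(\infty)=o$, where $P_i$ is the equation of $\gamma^*E_i$. This subset is a free orbit of the affine group of the line. Denote these orbits by $O_1,\dots,O_c$. Let $\ell\subset Z_{\beta^*}$ be the line of translates of the origin.

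{\bf Proposition 3.2.} {\it {\rm (i)} If $\Sigma_\beta\neq\emptyset$, then $A\cdot\beta\geqslant\delta$.

{\rm (ii)} As a set, $\Sigma_{\beta^*}\setminus\ell=O_1\cup\dots\cup O_c$.

{\rm (iii)} The scheme $\Sigma_{\beta^*}$ is reduced along each $O_j$.}

{\bf Proof.} For a point of $\Sigma_\beta$ write $y=b(t)\cdot y'$, where $b$ is the monic greatest common divisor of $x_0,\dots,x_n$. Then $y'$ defines a map $\gamma\colon\PP^1\to Y$ with $\gamma(\infty)=o$.

Suppose first that $\gamma$ is constant. Then $\beta$ is the sum of the local vectors $(\ord_{t_0}b,(\ord_{t_0}P_i))$ over $t_0\in\Aff^1$. At a root of $\prod P_i$ the local vector has $A$-degree at least $\delta$, by Lemma 3.2 and the product structure of $\cC_k$. At any other root of $b$ its $A$-degree is positive. So $A\cdot\beta\geqslant\delta$. For $\beta=\beta^*$ only one $t_0$ can occur, and the point lies on $\ell$.

Now suppose that $\gamma$ is non-constant. The polynomials $g^\flat$, where $g$ runs over the linear forms on $W$, have degree at most $A\cdot\beta$ and parametrize a curve through $\chi(o)$. This proves (i).

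Let $\beta=\beta^*$. Then these polynomials have no common zero, and they map $\PP^1$ birationally onto a curve of degree $\delta$. By (\ref{contact}) for $A-R_j$, the two forms that define $\Lambda_j$ give polynomials with a common root. So $\gamma$ parametrizes one of our $N$ curves. For $t_0\in\Aff^1$ put
$$
\beta(t_0)=\bigl(\ord_{t_0}b,\ (\ord_{t_0}P_i-\ord_{t_0}\gamma^*E_i)_{i\geqslant 1}\bigr).
$$
Apply (\ref{contact}) to a section of $A_j$ that does not vanish at $\gamma(t_0)$. This gives $A_j\cdot\beta(t_0)\geqslant 0$. The sum of these numbers over $t_0$ is $A_j\cdot\beta^*-\deg\gamma^*A_j$, which is $\leqslant 0$ by the choice of $\beta^*$. Since the $A_j$ span the Picard group, all $\beta(t_0)$ vanish. So $b=1$, the curve has the chosen class, and $P_i$ is the equation of $\gamma^*E_i$ for $i\geqslant 1$. Comparing degrees gives $P_0=g_0(y)/g_0(o)$. This proves (ii).

For (iii), take a tangent vector to $\Sigma_{\beta^*}$ at a point of $O_j$. The polynomials $g^\flat$, $g\in H^0(A_0)$, have no common zero. So they define a first order deformation of $\gamma$ that fixes $\gamma(\infty)$. It stays in $Y$, because it does so over the generic point of $\PP^1$. By (\ref{free}), such deformations form a space of dimension 2.

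Suppose this deformation is trivial. Then $y$ and $(g^\flat)$ can change only by scalar functions. They do not change at all, since they have no common zeros and their leading terms are fixed. Hence $\prod P_i^{b_i}$ does not change. The $P_i$ are coprime and all $b_i>0$, so no $P_i$ with $i\geqslant 1$ changes. Neither does $P_0=g_0(y)/g_0(o)$. The tangent space therefore has dimension at most 2. Q.E.D.

{\bf Proposition 3.3.} {\it We have $G_{\beta^*}\in c\,z^{-2}+z^{-1}U^*[[z]]$.}

{\bf Proof.} By (\ref{codim}) and (\ref{dim}), the expected dimension of $\cC_{k^*}\cap Z'_{\beta^*}$ is at least $re^*-\sum a_ik_i^*$. This number is the anticanonical degree of our curves on $Y$, which is 2 by (\ref{free}). The components $\overline{O_j}$ have dimension 2, so the intersection is proper. By Proposition 3.2 (iii) and \cite[7.1]{Fu}, each of them has multiplicity 1.

Since $O_j/\GG\cong\Aff^1$, the equivariant group $U^0$ of $O_j$ is $\ZZ_p$, and it is detected in ordinary cohomology. Thus, off $\ell$, the class $\varepsilon_{\beta^*}$ is the sum of the Thom classes of the $O_j$.

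The orbit map $(u,v)\mapsto u^{e^*}\cdot y((t-v)/u)$, with the analogous formula for the $P_i$, extends to an equivariant map $\Aff^2\to Z_{\beta^*}$. Both weights on $\Aff^2$ are 1. Only the origin is mapped to the origin, so this map is finite. The direct image of 1 under it is $\eu(Z_{\beta^*})/z^2$.

Subtract these $c$ direct images from $\varepsilon_{\beta^*}$. What remains is supported on $\ell$, so it is a multiple of $\eu(Z_{\beta^*})/z$. Now apply Lemma 3.1. Q.E.D.\vspace{0.2cm}

{\bf 3.5. End of the proof.} Take $\lambda(\beta)=A\cdot\beta$. The coefficient of $Q^{\beta^*}$ in $\partial G/G$ is
$$
\sum(-1)^{j-1}[A\cdot\beta_1]\,G_{\beta_1}\cdots G_{\beta_j},
$$
where the sum runs over the ordered decompositions $\beta^*=\beta_1+\dots+\beta_j$ into non-zero vectors.

Consider a non-zero term. By Lemma 3.1 and Proposition 3.2 (i), every summand with $k\neq 0$ has $A$-degree at least $\delta$. There is such a summand, because $k^*\neq 0$. A summand with $k=0$ has positive $A$-degree. Since $A\cdot\beta^*=\delta$, we must have $j=1$. By Proposition 3.3 the coefficient is therefore
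$$
[\delta]\,G_{\beta^*}\in\frac{c\,\delta}{z}+U^*[[z]].
$$
Theorem 2.1 now shows that $p^\nu$ divides $c\,\delta$. The integers $c$ and $\delta$ do not depend on $p$. So $\rho!$ divides $c\,\delta$, and
$$
\delta N\geqslant\delta c\geqslant\rho!.
$$
Theorem 0.1 is proved.

\end{document}
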